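\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb, stmaryrd, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dlog}{dlog}
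\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Semistable reduction for families of flat meromorphic connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that turning points can be resolved in families. Given an integrable connection relative to an excellent base of characteristic zero, we construct, after alterations, a proper logarithmically smooth family on which the connection has a good formal structure at every point, including the points of the degenerate fibres. This covers confluence and singular perturbation in any number of variables and parameters. The main input is a Hukuhara--Levelt--Turrittin theorem for arbitrary valued fields of residue characteristic zero, whose proof does not use the theorem of Kedlaya and Mochizuki. We also show by example that the irregularity b-divisor of a connection need not come from an ideal sheaf.
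\end{abstract}

\maketitle

\section*{Introduction}

By the Hukuhara--Levelt--Turrittin theorem, a connection over $\CC((z))$ acquires, after adjoining a root of $z$, a basis in which its matrix is a diagonal matrix plus a matrix with logarithmic poles. For flat connections in several variables, the corresponding normal form fails at certain points of the polar divisor, the \emph{turning points}. Sabbah \cite{sabbah} conjectured, for surfaces, that these can be removed by blowing up. This was proved in all dimensions by Kedlaya \cite{gf1, gf2} and Mochizuki \cite{mochizuki}, and refined by Kedlaya in \cite{gf3}.

The term \emph{turning point} comes from an older problem, in which the equation depends on parameters and no derivatives are taken with respect to them \cite{wasow}. The theorem of Kedlaya and Mochizuki does not address this problem. In this paper we resolve turning points in the presence of parameters, for algebraic connections in any number of variables. The rest of this introduction describes the result, the two ingredients of its proof, and its relation to earlier work.

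\subsection{Resolution of turning points in families}

Let $S$ be an integral excellent $\QQ$-scheme, such as a complex variety or $\Spec \CC\llbracket \hbar \rrbracket$. Let $\calE$ be a vector bundle on a smooth $S$-scheme $U$, with an integrable connection relative to $S$. Resolving the turning points of the generic fibre gives a resolution over a dense open subset of $S$. This leaves out the parameters at which singularities collide, or at which the coefficients of the connection become infinite.

Our main result (Theorem~\ref{T:main}) treats all parameters at once. It produces an alteration $T \to S$, a proper logarithmically smooth morphism of regular pairs $(Y,D) \to (T,D_T)$, and a generically finite morphism $Y \setminus D \to U$, such that at \emph{every} point $y \in Y$,
\[
\calE \otimes \widehat{\calO}_{Y,y}(*D) \cong \bigoplus_\alpha E(\omega_\alpha) \otimes \calR_\alpha.
\]
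Here $\calR_\alpha$ has logarithmic poles, and $E(\omega_\alpha)$ is the rank one connection given by a closed rational relative one-form $\omega_\alpha$. Each difference $\omega_\alpha - \omega_\beta$ with $\alpha \neq \beta$ is a nowhere vanishing logarithmic form divided by a monomial which vanishes at $y$.

The simplest example is the Airy equation $\hbar^2 u'' = xu$. The forms are $\pm x^{3/2} \hbar^{-1} \dlog x$, and near the origin $Y$ is obtained from the classical stretching $x = \hbar^{2/3} x'$. The theorem says that finitely many algebraic changes of variables of this sort always suffice. When $S$ is a point, one recovers resolution of turning points on algebraic varieties (Remark~\ref{R:absolute}).

As in de Jong's form of semistable reduction, we use alterations rather than modifications. We do not treat connections which are only analytic in the fibre directions, nor the associated Stokes phenomenon.

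\subsection{Connections over valued fields}

The first ingredient is a statement about fields. Let $K$ be an algebraically closed field with a Krull valuation of residue characteristic zero, and let $K_0$ be a subfield over which $K$ has finite transcendence degree. We show (Theorem~\ref{T:valued}) that every integrable connection over $K/K_0$ has a basis in which its matrix is a diagonal matrix of closed forms, plus a matrix whose entries are sums of terms $a \dlog f$ with $|a| \leq 1$. The rank of the valuation is arbitrary, and so is its restriction to the constants $K_0$.

This conclusion involves finitely many inequalities, so it holds on a neighborhood in the Riemann--Zariski space and survives every further blowup. No numerical criterion in terms of irregularity is needed. The delicate case is that of an immediate extension $L'(x)/L'$, with $x$ at distance $\rho > 0$ from $L'$. There $d/dx$ has norm $1/\rho$, but this norm is not attained. As a result, one can split a connection even when its spectral norm is exactly $1/\rho$, and what remains has a basis of horizontal sections.

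\subsection{Monomialization of closed forms}

To pass from a diagonal matrix modulo logarithmic terms to a direct sum, we need the leading terms of the forms $\omega_\alpha - \omega_\beta$ to have no zeros. The second ingredient (Proposition~\ref{P:monomial}) achieves this for any finite set of closed relative forms. We fibre by stable curves and compare a closed form with its restrictions to finitely many sections.

\subsection{Irregularity sheaves}

It is asserted in \cite{gf3} that, in the absence of parameters, irregularity along all divisorial valuations is computed by an ideal sheaf on the original space, the \emph{irregularity sheaf}. We give a counterexample of rank $2$ in three variables (Theorem~\ref{T:example}). So even when $S$ is a point, one cannot obtain a resolution by principalizing such an ideal.

\subsection{Some related work}

We indicate the closest earlier results, and the sources of the techniques that we use.

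\begin{itemize}
\item
Ordinary differential equations with a small parameter were reduced by finitely many stretchings by Iwano and Sibuya \cite{iwano-sibuya}. The dependence of the formal decomposition of an ordinary differential equation on parameters was studied by Babbitt and Varadarajan \cite{bv} and Sch\"afke \cite{schafke}.

\item
Connections on nonarchimedean curves were analyzed by Poineau and Pulita \cite{pp} and by Kedlaya \cite{curves}, who proved that the convergence polygon is constant near a point of type 4. Our \S\ref{subsec:immediate} is a counterpart of that result. The introduction of \cite{curves} proposes a higher-dimensional theory which would include good formal structures. Theorems~\ref{T:valued} and~\ref{T:main} supply one for algebraic connections in residue characteristic zero.

\item
Mochizuki \cite{mochizuki-bounded} recently proved that connections of bounded rank and irregularity are parametrized by a variety over which they admit a simultaneous resolution. The fibres there are smooth, with relative normal crossings boundary. Our concern is the complementary one of how a given family degenerates.

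\item
The splitting arguments of \S\ref{sec:complete} are classical; see \cite{dwork-robba, book}, and \cite{kedlaya-xiao, ohkubo} for several derivations. Induction on the transcendence defect of a valuation is the strategy of \cite{gf2}. The seminorm in \S\ref{subsec:rank one} is a version of Temkin's K\"ahler seminorm \cite{temkin-metric}. The induction in \S\ref{sec:monomial} follows de Jong \cite{dejong}, and the nonvanishing condition it achieves is modeled on Kato's cleanness \cite{kato-clean}. The surface used in \S\ref{sec:example} is due to Serre \cite[Chapter~VI, \S 3]{hartshorne}.
\end{itemize}

\section{Differential modules over complete fields} \label{sec:complete}

We begin with a splitting lemma and its consequences for indecomposable modules. All fields in this paper, including residue fields, have characteristic zero.

\subsection{A splitting lemma}

\begin{defn}
Let $K/K_0$ be a field extension of finite transcendence degree. A \emph{$\nabla$-module} over $K/K_0$ is a finite-dimensional $K$-vector space $M$ with an integrable connection $M \to M \otimes \Omega_{K/K_0}$. A change of basis $G$ replaces the connection matrix $A$ with $G^{-1}AG + G^{-1}dG$. For $\omega$ a closed form, $E(\omega)$ is the module of rank one with connection matrix $\omega$. We write $\dlog f = df/f$.
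\end{defn}

\begin{lemma} \label{L:split}
Let $R$ be a ring which is $\pi$-adically separated and complete for a nonzerodivisor $\pi$. Let $\delta$ be a derivation of $R$ with $\delta \pi \in \pi R$. Let $A = (A_{ij})_{i,j \in \{1,2\}}$ be a block matrix of size $r$ over $R$, with $A_{12}$ and $A_{21}$ divisible by $\pi$. Suppose that for $i \neq j$ and all $k \in \ZZ$, the map
\[
\Phi_{ij}(X) = \delta X + A_{ii} X - X A_{jj}
\]
is bijective on matrices over $\pi^k R$. Then there exists $G \equiv 1 \pmod{\pi}$ such that $G^{-1}AG + G^{-1}\delta G$ is block diagonal. Moreover, the resulting decomposition is preserved by every linear endomorphism of $R[1/\pi]^r$ which commutes with $\delta + A$.
\end{lemma}
\begin{proof}
Put $X_0 = 0$ and $X_{k+1} = \Phi_{21}^{-1}(X_k A_{12} X_k - A_{21})$. Then $X_{k+1} - X_k$ is divisible by $\pi^{k+1}$. The limit $X$ is divisible by $\pi$ and satisfies
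\[
\delta X + A_{21} + A_{22} X = X(A_{11} + A_{12} X).
\]
This says that the graph of $X$ is stable under $\delta + A$. Exchanging the indices gives a matrix $X'$, and we take $G = \left(\begin{smallmatrix} 1 & X' \\ X & 1 \end{smallmatrix}\right)$. The new diagonal blocks $A'_{ii}$ are congruent to $A_{ii}$ modulo $\pi$.

An off-diagonal block $H$ of an endomorphism commuting with $\delta + A$ satisfies $\delta H + A'_{ii} H - H A'_{jj} = 0$. If $H$ is divisible by $\pi^k$, then $\Phi_{ij}(H)$ is divisible by $\pi^{k+1}$, and hence so is $H$. Thus $H = 0$.
\end{proof}

\begin{remark} \label{R:commute}
Suppose that $\delta + A$ is a multiple of one operator $\nabla_\del$ of a connection, and that another operator $\nabla_\xi$ on $R[1/\pi]^r$ commutes with $\nabla_\del$. The off-diagonal blocks of $\nabla_\xi$ are then linear and commute with $\nabla_\del$, so they vanish.
\end{remark}

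\subsection{Indecomposable modules}

\begin{hypothesis} \label{H:complete}
Throughout this subsection, let $L$ be an algebraically closed field which is complete for a nontrivial real valuation $|\cdot|$. Write $\frako_L$ for its valuation ring, and give matrices the supremum norm. Let $\del_1,\dots,\del_N$ be commuting nonzero bounded derivations of $L$.

A \emph{$\nabla$-module over $L$} is a finite-dimensional vector space with commuting operators $\nabla_1,\dots,\nabla_N$ satisfying the Leibniz rule. A \emph{form} is a tuple $\omega \in L^N$, and it is \emph{closed} if $\del_i \omega_j = \del_j \omega_i$ for all $i,j$. For $\phi \in L$, put $d\phi = (\del_i \phi)_i$.
\end{hypothesis}

The trace of the connection matrix is closed. So any nonzero $\nabla$-module is $E(\tau) \otimes M'$, with $\tau$ closed and $M'$ of trivial determinant.

\begin{defn} \label{D:dominate}
We say that $\lambda \in L^\times$ \emph{dominates} $\del_i$ if the following conditions hold.
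\begin{enumerate}
\item[(i)] We have $|\del_i a| < |\lambda a|$ for all $a \in L^\times$.
\item[(ii)] If $A_1, A_2$ are square matrices over $\frako_L$ whose reductions have no common eigenvalue, then $X \mapsto \lambda^{-1} \del_i X + A_1 X - X A_2$ is surjective on matrices over $L$.
\end{enumerate}
The map $X \mapsto A_1X - XA_2$ is a bijective isometry. So (i) implies that the map in (ii) is an isometry. By a geometric series, $\lambda$ dominates $\del_i$ whenever $|\lambda|$ exceeds the operator norm $|\del_i|$.
\end{defn}

\begin{defn} \label{D:cyclic}
Fix $i$ and a nonzero vector $f$ in a $\nabla$-module. Let $\nabla_i^l f = \sum_{j=1}^l a_j \nabla_i^{l-j} f$ be the shortest relation among its iterates, and put $s_i(f) = \max_j |a_j|^{1/j}$.

Suppose that $|\lambda| \geq s_i(f)$ and that $\lambda$ satisfies (i). On the vectors $\lambda^{-j} \nabla_i^j f$ with $0 \leq j < l$, the operator $\lambda^{-1} \nabla_i$ then has a matrix over $\frako_L$. Its reduction is the companion matrix of the reduction of $z^l - \sum_j a_j \lambda^{-j} z^{l-j}$, so it is not nilpotent if $|\lambda| = s_i(f)$.

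We call $f$ \emph{cyclic} for $\nabla_i$ if $l$ is the rank of the module. Cyclic vectors exist by \cite[Theorem~5.4.2]{book}.
\end{defn}

\begin{lemma} \label{L:indecomposable}
Let $M$ be an indecomposable $\nabla$-module over $L$ with trivial determinant, and let $f$ be cyclic for $\nabla_i$. If $\lambda$ dominates $\del_i$, then $s_i(f) \neq |\lambda|$.
\end{lemma}
\begin{proof}
Suppose that $s_i(f) = |\lambda|$, and let $A$ be the matrix of $\lambda^{-1} \nabla_i$ from Definition~\ref{D:cyclic}. Its trace has the form $\lambda^{-1} \del_i u/u$, which reduces to $0$. The reduction of $A$ is not nilpotent, so it has two distinct eigenvalues.

By (i), a change of basis in $\GL_r(\frako_L)$ acts on the reduction by conjugation. We may thus assume that the reduction is block diagonal, with two blocks having no common eigenvalue. Lemma~\ref{L:split} applies with $R = \frako_L$, $\delta = \lambda^{-1} \del_i$, and $|\pi| < 1$ close enough to $1$. By Remark~\ref{R:commute}, $M$ decomposes, a contradiction.
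\end{proof}

\begin{lemma} \label{L:small}
Suppose that $|\del_i| \leq 1$ for all $i$. Then every indecomposable $\nabla$-module $M$ over $L$ is $E(\tau) \otimes \calR$, where $\tau$ is closed and $\calR$ has a basis on which all of the $\nabla_i$ have matrices over $\frako_L$.
\end{lemma}
\begin{proof}
We may assume that $M$ has trivial determinant. Fix $i$. By Lemma~\ref{L:indecomposable}, a cyclic vector $f$ has $s_i(f) \leq 1$, so its iterates span a $\nabla_i$-stable lattice. (By a lattice we mean a finitely generated, hence free, $\frako_L$-submodule spanning $M$.) All multiples of this lattice are also stable, so the iterates of any vector are bounded.

It follows that $s_i(f') \leq 1$ for every $f' \neq 0$. Otherwise, take $|\lambda| = s_i(f') > 1$ in Definition~\ref{D:cyclic}. Then $\lambda^{-k} \nabla_i^k$ reduces to the $k$-th power of a matrix which is not nilpotent, and some vector has unbounded iterates.

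Consequently, the smallest $\nabla_i$-stable $\frako_L$-module containing a given lattice is again a lattice. Perform this operation for $i = 1,\dots,N$ in turn. Since the $\nabla_i$ commute, each step preserves the stability achieved before.
\end{proof}

\section{Connections over valued fields} \label{sec:valued}

In this section we prove the local form of our main result, first for real valuations and then by induction on the rank.

\subsection{Statement of the theorem}

\begin{defn}
Let $K$ be a field with a Krull valuation, with valuation ring $\frako_K$ and maximal ideal $\frakm_K$. For $K_0$ a subfield, let $\Omega^\circ_{K/K_0}$ be the $\frako_K$-submodule of $\Omega_{K/K_0}$ generated by the forms $\dlog f$ with $f \in K^\times$. It spans $\Omega_{K/K_0}$ over $K$.
\end{defn}

\begin{theorem} \label{T:valued}
Let $K$ be an algebraically closed field with a Krull valuation of residue characteristic zero. Let $K_0$ be a subfield over which $K$ has finite transcendence degree. Then every $\nabla$-module $M$ over $K/K_0$ has a basis whose connection matrix is
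\[
\diag(\omega_1,\dots,\omega_r) + A,
\]
where the $\omega_i \in \Omega_{K/K_0}$ are closed and $A$ has entries in $\Omega^\circ_{K/K_0}$.
\end{theorem}

We may replace $K_0$ with its algebraic closure in $K$. The proof is completed in \S\ref{subsec:any rank}.

\subsection{Monomial coordinates}

\begin{hypothesis} \label{H:rank one}
Until the end of \S\ref{subsec:rank one}, assume that $K_0$ is algebraically closed and that the valuation on $K$ has rank one. Let $\widehat{K}$ be the completion of $K$.
\end{hypothesis}

We use two standard facts about a henselian field of residue characteristic zero. A maximal subfield of its valuation ring maps isomorphically onto the residue field. Also, it is algebraically closed if its residue field is algebraically closed and its value group is divisible.

\begin{defn} \label{D:coordinates}
Choose a maximal subfield $\kappa_0$ of $\frako_{K_0}$, and a maximal subfield $\kappa$ of $\frako_K$ containing $\kappa_0$. Let $x_1,\dots,x_e$ be a transcendence basis of $\kappa/\kappa_0$. Choose $x_{e+1},\dots,x_m \in K^\times$ whose values form a $\QQ$-basis of $|K^\times|/|K_0^\times|$. Fix compatible roots of the latter elements, giving monomials $x^\gamma$ for $\gamma \in \QQ^{m-e}$. Put
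\[
V = \bigoplus_\gamma \kappa x^\gamma, \qquad P = K_0 \otimes_{\kappa_0} V.
\]
If $\{b_l\}$ is a $\kappa_0$-basis of $\kappa$, then for $c_{l,\gamma} \in K_0$ we have
\begin{equation} \label{eq:orthogonal}
\Bigl| \sum_{l,\gamma} c_{l,\gamma} b_l x^\gamma \Bigr| = \max_{l,\gamma} |c_{l,\gamma} x^\gamma|.
\end{equation}
So $P$ is a subring of $K$, and each nonzero element of $P$ is a unit of $P$ times an element of $1 + (P \cap \frakm_K)$. The closure $L_m$ of $P$ in $\widehat{K}$ is therefore a field. It has the same residue field and value group as $K$, so it is algebraically closed.

For $i \leq m$, the $\kappa_0$-linear derivation $\del_i = x_i \del/\del x_i$ of $V$ preserves each $\kappa x^\gamma$. By \eqref{eq:orthogonal}, it extends to a $K_0$-linear derivation of $L_m$ of norm at most $1$. These derivations commute, and $\del_i$ kills $\kappa$ for $i > e$.
\end{defn}

\begin{lemma} \label{L:closed dense}
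Every closed form $\eta \in L_m^m$ is a limit of tuples $(f_i) \in P^m$ for which $\sum_i f_i \dlog x_i$ is closed in $\Omega_{K/K_0}$.
\end{lemma}
\begin{proof}
The map $\Delta \colon (f_i) \mapsto (\del_i f_j - \del_j f_i)$ from $V^m$ to $V^{m \times m}$ is $\kappa_0$-linear and respects the grading by $\gamma$. Choose a graded $\kappa_0$-linear map $h$ with $\Delta h \Delta = \Delta$. By \eqref{eq:orthogonal}, $h$ extends $K_0$-linearly and continuously to $L_m^{m \times m}$. If $\eta_k \in P^m$ tends to $\eta$, then $\eta_k - h \Delta \eta_k$ is killed by $\Delta$ and also tends to $\eta$. Finally, $P$ is algebraic over $K_0(x_1,\dots,x_m)$, so $df = \sum_i \del_i f \dlog x_i$ for $f \in P$.
\end{proof}

\subsection{Immediate extensions} \label{subsec:immediate}

We now build a tower $L_m \subset L_{m+1} \subset \cdots \subset L_N = \widehat{K}$. If $L_{j-1} \neq \widehat{K}$, choose $x_j \in K \setminus L_{j-1}$, and let $L_j$ be the closure of $L_{j-1}[x_j]$. The next lemma shows that $L_j$ is again an algebraically closed field. Hence the $x_j$ are algebraically independent over $K_0$, and the process stops.

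\begin{lemma} \label{L:immediate}
Write $L' = L_{j-1}$, $L = L_j$, and $x = x_j$. Put $\rho = \inf_{a \in L'} |x-a| > 0$.
\begin{enumerate}
\item[(a)] The ring $L$ is an algebraically closed field.
\item[(b)] The $L'$-linear derivation $\del_j = d/dx$ extends continuously to $L$, and $|\del_j f| < |f|/\rho$ for all $f \in L^\times$. The derivations $\del_i$ with $i<j$ extend to bounded derivations of $L$ which kill $x$. All of these derivations commute.
\item[(c)] For $\rho' > \rho$ and $f \in L$, there exists $g \in L$ with $\del_j g = f$ and $|g| \leq \rho' |f|$. The kernel of $\del_j$ is $L'$.
\item[(d)] Every $\lambda \in L'$ with $|\lambda| \geq 1/\rho$ dominates $\del_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $L'$ has the same residue field and value group as $\widehat{K}$, the infimum $\rho$ is not attained. Let $f \in L'[x]$ be nonzero. Take $a \in L'$ with $|x-a|$ so close to $\rho$ that $|x-a| < |x-b|$ for every root $b$ of $f$. Factoring $f$, we find
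\begin{equation} \label{eq:taylor}
f = \sum_k f_k (x-a)^k, \qquad |f_0| = |f|, \qquad |f_k| \, |x-a|^k < |f| \quad (k > 0).
\end{equation}
Thus $1/f \in L$, so $L$ is a complete field. It has the same residue field and value group as $L'$, which proves (a).

By \eqref{eq:taylor}, $|\del_j f| < |f|/\rho$ for nonzero polynomials $f$. Any element of $L^\times$ is a polynomial plus an element of smaller norm, so the strict inequality persists on $L^\times$. For $i<j$ we have
\[
\del_i f = \sum_k \del_i(f_k)(x-a)^k - \del_i(a) \, \del_j f.
\]
Since $a$ stays bounded as $|x-a|$ approaches $\rho$, this proves (b).

For a polynomial $f$, take $|x-a| < \rho'$ and integrate \eqref{eq:taylor} term by term. This gives a polynomial $g$ as in (c). A general $f$ is a convergent sum of polynomials of norm at most $|f|$, and we add up their primitives. Now suppose that $\del_j f = 0$, and let $g$ be a polynomial with $|f - g| \leq \epsilon$. Then $|\del_j g| \leq \epsilon/\rho$, so $g$ lies within $\rho' \epsilon/\rho$ of $L'$. Hence $f \in L'$, proving (c).

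In (d), condition (i) of Definition~\ref{D:dominate} follows from (b). For (ii), suppose first that $A_1, A_2$ have entries in $L'$. On polynomial matrices, the map in question is the sum of an invertible operator and a locally nilpotent operator commuting with it. So its image is dense, and it is surjective because it is an isometry. In general, $A_1$ and $A_2$ have the same reductions as some matrices over $L'$. The map then differs from a bijective isometry by an operator of norm less than $1$, so it is again surjective.
\end{proof}

\begin{prop} \label{P:descent}
For $j > m$, every indecomposable $\nabla$-module over $L_j$ has the form $E(d\phi) \otimes (M_0 \otimes_{L_{j-1}} L_j)$, with $\phi \in L_j$ and $M_0$ a $\nabla$-module over $L_{j-1}$.
\end{prop}
\begin{proof}
Keep the notation of Lemma~\ref{L:immediate}. Write the module as $E(\tau) \otimes M'$, with $M'$ of trivial determinant. Choose $\phi$ with $\del_j \phi = \tau_j$. The closed form $\tau - d\phi$ has last component zero, so its other components are killed by $\del_j$ and lie in $L'$. It thus suffices to show that $M'$ descends to $L'$.

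Let $f \in M'$ be cyclic for $\nabla_j$. By Lemmas~\ref{L:indecomposable} and~\ref{L:immediate}(d), $s_j(f) < 1/\rho$. Choose a nonzero $\lambda \in L'$ with $s_j(f) \leq |\lambda| < 1/\rho$. On the basis $\lambda^{-k} \nabla_j^k f$, the matrix $A$ of $\nabla_j$ has norm at most $|\lambda|$.

Fix $\rho'$ with $\rho < \rho' < 1/|\lambda|$. Put $G_0 = 1$, and choose $G_{k+1}$ with $\del_j G_{k+1} = -AG_k$ and $|G_{k+1}| \leq \rho' |\lambda| \, |G_k|$. Then $G = \sum_k G_k$ is invertible and $\del_j G + AG = 0$. So $\ker \nabla_j$ is an $L'$-structure on $M'$. It is stable under the other $\nabla_i$, because they commute with $\nabla_j$.
\end{proof}

\subsection{Valuations of rank one} \label{subsec:rank one}

Each $\del_i$ restricts to a $K_0$-linear derivation $K \to \widehat{K}$. We can therefore evaluate a form $\omega \in \Omega_{K/K_0}$ on $\del_i$. The identity $d\omega(\del_i,\del_j) = \del_i (\omega(\del_j)) - \del_j (\omega(\del_i))$, which is clear for $\omega = a\,db$, shows that $M \otimes_K \widehat{K}$ is a $\nabla$-module over $\widehat{K}$.

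\begin{prop} \label{P:rank one}
Modulo $\frakm_K \Omega^\circ_{K/K_0}$, the connection matrix of $M$ on a suitable basis is block diagonal, with blocks
\[
\omega_\alpha \cdot 1 + \sum_{i=1}^m B_{\alpha,i} \dlog x_i.
\]
Here $\omega_\alpha \in \Omega_{K/K_0}$ is closed, and the $B_{\alpha,i}$ are matrices over $\kappa$ such that for each $\alpha$, the operators $\del_i + B_{\alpha,i}$ commute.
\end{prop}
\begin{proof}
Define a seminorm on $\Omega_{K/K_0}$ by $\|\omega\| = \inf\{|c| : \omega \in c\,\Omega^\circ_{K/K_0}\}$. Forms with $\|\omega\| < 1$ lie in $\frakm_K \Omega^\circ_{K/K_0}$. Since $\|da\| \leq |a|$, the map $d$ extends to a continuous derivation from $\widehat{K}$ to the separated completion of $\Omega_{K/K_0}$.

Put $\theta_i = \dlog x_i$ for $i \leq m$ and $\theta_i = dx_i$ for $i > m$. The continuous derivation $a \mapsto da - \sum_i \del_i(a) \theta_i$ kills $K_0$ and all of the $x_i$. It therefore kills the dense subring $P[x_{m+1},\dots,x_N]$, and so vanishes. Consequently,
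\begin{equation} \label{eq:seminorm}
\|\omega\| \leq \max_i |\omega(\del_i)| \, \|\theta_i\| \qquad (\omega \in \Omega_{K/K_0}),
\end{equation}
and $\|\theta_i\| \leq 1$ for $i \leq m$.

Apply Proposition~\ref{P:descent} for $j = N,\dots,m+1$, decomposing into indecomposable modules at each step. Then apply Lemma~\ref{L:small} over $L_m$. We obtain
\[
M \otimes_K \widehat{K} \cong \bigoplus_\alpha E(d\phi_\alpha + \eta_\alpha) \otimes (\calR_\alpha \otimes_{L_m} \widehat{K}).
\]
Here $\phi_\alpha \in \widehat{K}$, $\eta_\alpha$ is a closed form over $L_m$, and $\calR_\alpha$ has a basis on which $\nabla_1,\dots,\nabla_m$ have matrices $\tilde{B}_{\alpha,i}$ over $\frako_{L_m}$. Let $B_{\alpha,i}$ be the matrix over $\kappa$ with the same reduction as $\tilde{B}_{\alpha,i}$. For $i \leq m$, $\del_i$ preserves $\kappa$ and the maximal ideal of $\frako_{L_m}$. So the operators $\del_i + B_{\alpha,i}$ commute.

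Approximate $\phi_\alpha$ by an element of $K$, and $\eta_\alpha$ as in Lemma~\ref{L:closed dense}. This gives a closed form $\omega_\alpha \in \Omega_{K/K_0}$. Also approximate the above basis by a basis of $M$. Since the $\del_i$ are continuous, the new connection matrix differs from the asserted one by a matrix whose value on $\del_i$ is as close as we like to $\bigoplus_\alpha (\tilde{B}_{\alpha,i} - B_{\alpha,i})$ for $i \leq m$, and to $0$ for $i > m$. By \eqref{eq:seminorm}, we can make the entries of this difference have seminorm less than $1$.
\end{proof}

\subsection{Valuations of arbitrary rank} \label{subsec:any rank}

\begin{proof}[Proof of Theorem~\ref{T:valued}]
Let $t$ be a transcendence basis of $K/K_0$. The coefficients of a connection matrix of $M$ with respect to $dt$ are algebraic over $k(t)$, for some finitely generated subfield $k$ of $K_0$. We may replace $K$ and $K_0$ with the algebraic closures of $k(t)$ and $k$. The valuation then has finite rank, and we induct on the rank. In rank zero, $\Omega^\circ_{K/K_0} = \Omega_{K/K_0}$ and there is nothing to prove.

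In positive rank, apply Proposition~\ref{P:rank one} to the coarsening of rank one. The maximal ideal of this coarsening is contained in $\frako_K$, so the error term lies in $\Omega^\circ_{K/K_0}$ for the original valuation. This remains true after a change of basis over $\kappa$, since $\kappa$ lies in the valuation ring of the coarsening. The original valuation restricts to a valuation of smaller rank on $\kappa$. The map $\Omega_{\kappa/\kappa_0} \to \Omega_{K/K_0}$ preserves closed forms and carries $\Omega^\circ_{\kappa/\kappa_0}$ into $\Omega^\circ_{K/K_0}$.

Fix a block $\alpha$. The operators $\del_i + B_{\alpha,i}$ with $i \leq e$ define a $\nabla$-module over $\kappa/\kappa_0$. The $B_{\alpha,i}$ with $i > e$ are commuting horizontal endomorphisms of it. Choose a composition series for all of these operators. The eigenvalues of a horizontal endomorphism lie in $\kappa_0$, so on each successive quotient, $B_{\alpha,i}$ acts for $i>e$ as a scalar $c_i \in \kappa_0$. The form $\sum_{i>e} c_i \dlog x_i$ is closed.

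Choose a basis of each quotient by the induction hypothesis, and lift these bases. The matrix $\sum_i B_{\alpha,i} \dlog x_i$ becomes block triangular, with diagonal blocks of the required shape. Now multiply the basis vectors belonging to the $l$-th quotient by $c^l$, for some $c \in \kappa^\times$. This adds multiples of $\dlog c$ to the diagonal, and multiplies the blocks above the diagonal by positive powers of $c$. For $c$ small enough, it moves the entries of those blocks into $\Omega^\circ_{K/K_0}$. None of these changes of basis affects the scalar term $\omega_\alpha \cdot 1$, so the theorem follows.
\end{proof}

\section{Monomialization of closed forms} \label{sec:monomial}

We next construct the spaces on which our decompositions will live.

\subsection{Logarithmic models}

\begin{hypothesis} \label{H:base}
Throughout \S\ref{sec:monomial} and \S\ref{sec:main}, let $S$ be an integral, noetherian, separated, excellent $\QQ$-scheme with function field $K_0$. Let $K$ be a finitely generated extension of $K_0$.
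\end{hypothesis}

\begin{defn}
A \emph{regular pair} $(Y,D)$ consists of a regular integral scheme and a strict normal crossings divisor. We equip it with the divisorial log structure. A \emph{logarithmic model} of $K/K_0$ is a dominant log smooth morphism $(Y,D) \to (T,D_T)$ of regular pairs, proper over $S$, whose function fields are compatibly finite extensions of $K$ and $K_0$.

Write $\Omega_Y$ for the sheaf of logarithmic one-forms of $Y$ relative to $T$. It is locally free, with local bases of the form $\dlog u_1,\dots,\dlog u_n$. The dual bases consist of commuting derivations.

A \emph{monomial} is a local section of $\calO_Y(*D)^\times$. The \emph{content} $\frakc(\omega)$ of $\omega \in \Omega_{K/K_0}$ is the fractional ideal generated by its coefficients in a local basis of $\Omega_Y$. We use the same terms on log regular schemes which are log smooth over $T$.
\end{defn}

We will use the following results.
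\begin{itemize}
\item
An integral excellent $\QQ$-scheme has a proper resolution of singularities on which the inverse image of a given proper closed subset is a strict normal crossings divisor \cite{temkin1, temkin2}.
\item
The moduli stack of stable pointed curves has a finite surjective cover by a projective scheme \cite[2.24]{dejong}. Hence a stable pointed curve over a finitely generated extension of $K_0$ extends, after a finite extension, over some proper $S$-scheme with that function field.
\item
A scheme which is log smooth over a regular pair is log regular. Its log structure consists of the functions which are invertible off the boundary \cite{kato-toric, niziol}.
\item
On a log regular scheme, finitely many fractional ideals which are \'etale locally generated by monomials can be made invertible by log blowups, and further log blowups yield a regular pair \cite[\S\S 4--5]{niziol}. Log blowups are log \'etale, so they preserve logarithmic one-forms.
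\end{itemize}

\begin{prop} \label{P:monomial}
Let $\calF$ be a finite subset of $K^\times$, and let $\calW$ be a finite set of nonzero closed forms in $\Omega_{K/K_0}$. Then there is a logarithmic model with the following properties.
\begin{enumerate}
\item[(a)] The fractional ideals $f\calO_Y$ for $f \in \calF$, and $\frakc(\omega)$ for $\omega \in \calW$, are each locally generated by one monomial.
\item[(b)] At each point, these ideals together with $\calO_Y$ are totally ordered by inclusion.
\end{enumerate}
\end{prop}

\begin{remark} \label{R:dominate}
Let $X$ be an integral proper $S$-scheme with function field $K$, and let $Z$ be a proper closed subset. By enlarging $\calF$, we can ensure that $Y \to X$ is a morphism and that the inverse image of $Z$ lies in $D$.

To see this, cover $X$ by finitely many affines, each lying over an affine of $S$. For each of them, add to $\calF$ a finite set of nonzero algebra generators and one nonzero function vanishing on $Z$. Given $y \in Y$, choose a valuation ring $\frako$ dominating $\calO_{Y,y}$. By (b),
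\begin{equation} \label{eq:valuation}
\calF \cap \frako \subseteq \calO_{Y,y}.
\end{equation}
One of the affine rings is contained in $\frako$, and hence in $\calO_{Y,y}$.
\end{remark}

\subsection{Fibration by stable curves} \label{subsec:curves}

We prove Proposition~\ref{P:monomial} by induction on the transcendence degree $n$ of $K/K_0$. If $n = 0$, then $\calW$ is empty. We normalize $S$ in $K$, blow up the pairwise sums of the ideals in (b), resolve singularities, and take $T = Y$.

Let $n > 0$. Write $K$ as the function field of a smooth projective geometrically connected curve $C$ over a subfield $F \supseteq K_0$. We may freely replace $F$ with a finite extension. For $\omega \in \calW$, let $\omega_{C}$ be its image in $\Omega_{K/F}$. Choose a finite set $\Sigma \subset C(F)$ of at least three points, containing:
\begin{itemize}
\item the zeros and poles of each $f \in \calF$ and of each nonzero $\omega_C$;
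\item the poles of each $\omega \in \calW$, viewed as a rational section of $\Omega_{C/K_0}$.
\end{itemize}
We may assume that $(C,\Sigma)$ extends to a stable pointed curve $\calC \to B_0$, where $B_0$ is a normal proper $S$-scheme with function field $F$.

\begin{lemma} \label{L:sections}
There are a finite extension $F'/F$ and a finite set $\Sigma' \subset C(F') \setminus \Sigma$ with the following property. Let $B \to B_0$ be an alteration, with $B$ normal and with function field containing $F'$. For each geometric point $b$ of $B$ and each component $\Gamma$ of $\calC_b$, some $\sigma \in \Sigma'$ extends to a section near $b$ such that $\sigma(b)$ is a smooth unmarked point of $\calC_b$ lying on $\Gamma$.
\end{lemma}
\begin{proof}
Each point of $B_0$ has a connected affine \'etale neighborhood $W$ with sections into the smooth unmarked locus which meet every component of the geometric fibre over that point. Their sum is ample on that fibre, hence on nearby fibres. After shrinking $W$, they thus meet every component of every geometric fibre. Finitely many such $W$ cover $B_0$.

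Let $F'$ be a Galois extension containing their function fields, and let $\Sigma'$ consist of all conjugates of these sections. Each connected component of $W \times_{B_0} B$ is separated, \'etale, and birational over $B$. It is therefore an open subscheme of $B$, which gives the claim.
\end{proof}

There is a proper closed subset $Z \subset B_0$ off which $\calC$ is smooth, and off which the following holds away from the marked sections: each $f$ is a unit, each $\omega$ is regular, and each nonzero $\omega_C$ is nowhere zero.

Apply the induction hypothesis and Remark~\ref{R:dominate} to $F'/K_0$. Use the nonzero forms among the $\sigma^* \omega$, for $\omega \in \calW$ and for $\sigma \in \Sigma \cup \Sigma'$ at which $\omega$ is regular. We obtain a logarithmic model $(B,D_B) \to (T,D_T)$ with a morphism $B \to B_0$, such that the inverse image of $Z$ lies in $D_B$.

Put $Y_1 = \calC \times_{B_0} B$, and let $D_1$ be the union of the marked sections and the inverse image of $D_B$. Then $Y_1$ is log smooth over $B$, hence over $T$. Each $f \in \calF$ is a monomial on $Y_1$.

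\begin{lemma} \label{L:content}
For $\omega \in \calW$, the content $\frakc(\omega)$ on $Y_1$ is \'etale locally generated by monomials.
\end{lemma}
\begin{proof}
Let $\fraka$ be the fractional ideal defined by $\omega_C$ as a section of the line bundle of logarithmic forms of $Y_1/B$. It is either zero or locally generated by a monomial. Let $y$ be a geometric point of $Y_1$, closed in its fibre, with image $b$ in $B$. We will find one of the forms $\eta = \sigma^* \omega$ such that
\begin{equation} \label{eq:goal}
\omega - \eta \in \fraka \, \Omega_{Y_1} \quad \text{at } y.
\end{equation}
Then $\frakc(\omega) = \fraka + \frakc(\eta) \calO_{Y_1}$ near $y$, which proves the lemma.

Let $R$ and $R_B$ be the completed strict henselizations at $y$ and $b$. If $y$ is a smooth point of its fibre, then $R = R_B \llbracket x \rrbracket$, where we take $x = 0$ to be the marked section if there is one through $y$. If $y$ is a node, then $R = R_B \llbracket x,x' \rrbracket/(xx' - t)$ for a monomial $t \in R_B$ \cite[2.23]{dejong}. Put $\theta = dx$ and $\del = \del/\del x$ at an unmarked smooth point. Put $\theta = \dlog x$ and $\del = x\del/\del x$ otherwise.

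Let $\xi_i$ be commuting derivations dual to a basis $\theta_i = \dlog u_i$ of $\Omega_B$, and extend them to $R$ so that they kill $x$. Write $\omega = a \theta + \sum_i h_i \theta_i$. Then $a$ generates $\fraka R$. If $a \neq 0$, then $a$ is a unit times $x^k \mu$, with $\mu$ a monomial from $B$ and $k \in \ZZ$; at an unmarked smooth point, $k = 0$. Since $\omega$ is closed,
\[
\del h_i = \xi_i a \in aR.
\]

Elements of $R(*D_1)$ have unique expansions $\sum_{l \in \ZZ} c_l x^l$ with $c_l \in R_B(*D_B)$. Such an element lies in $R$ exactly when $c_l \in R_B$ for $l \geq 0$ and, for $l<0$, either $c_l \in t^{-l} R_B$ (at a node) or $c_l = 0$ (at a smooth point). So membership in $aR$ can be tested term by term. As nonzero integers are units, $h_i$ is congruent to its constant term modulo $aR$. Thus
\begin{equation} \label{eq:constant term}
\omega \equiv \beta(\omega) \pmod{a\,\Omega_{Y_1} \otimes R}, \qquad \beta(\omega) \in \Omega_B \otimes R_B(*D_B),
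\end{equation}
where $\beta(\omega)$ is the constant term of $\sum_i h_i \theta_i$.

Suppose that $y$ is an unmarked smooth point of the form $\sigma(b)$, with $\sigma \in \Sigma'$. Taking $x$ to vanish along $\sigma$, we get $\beta(\omega) = \sigma^* \omega$, and so \eqref{eq:goal} holds at $\sigma(b)$. If $\fraka = 0$, this shows that $\omega = \sigma^* \omega$ everywhere. We may thus assume that $\fraka \neq 0$.

Next suppose that $y$ lies on a marked section $\sigma$ and that $k > 0$. By \eqref{eq:constant term}, $\omega$ is regular at the point $\sigma$ of $C$, and $\beta(\omega) = \sigma^* \omega$. This again gives \eqref{eq:goal}.

In the remaining cases, we choose a branch of the fibre at $y$, with generic point $\frakq \in \Spec R$, and a monomial $\nu$ from $B$. At a smooth point, we have $k \leq 0$; take the only branch, and $\nu = \mu$. At a node, exchange $x$ and $x'$ if necessary to get $k \geq 0$; take the branch $x = 0$, and $\nu = t^k \mu$. In both cases, $\nu \in aR$ and $\nu/a$ is a unit in $R_\frakq$.

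Let $\Gamma$ be the component of the geometric fibre containing this branch. Choose $\sigma \in \Sigma'$ for $\Gamma$ as in Lemma~\ref{L:sections}, and put $\omega' = \omega - \sigma^* \omega$. We have seen that $\omega' \in \fraka\,\Omega_{Y_1}$ at $\sigma(b)$, so the same holds at the generic point of $\Gamma$. By \eqref{eq:constant term}, the coefficients of $(\beta(\omega) - \sigma^*\omega)/\nu$ then lie in $R_\frakq \cap \Frac R_B$. This intersection is $R_B$, because $R_B \to R_\frakq$ is faithfully flat. Since $\nu \in aR$, \eqref{eq:constant term} now yields \eqref{eq:goal}.
\end{proof}

To finish the proof of Proposition~\ref{P:monomial}, take log blowups of $Y_1$ which make the ideals in (b) and their pairwise sums invertible, and which yield a regular pair $(Y,D)$. If the sum of two invertible ideals in a local ring is invertible, then one contains the other. This gives (a) and (b). \qed

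\section{Good formal structures in families} \label{sec:main}

We now combine Theorem~\ref{T:valued} with Proposition~\ref{P:monomial}.

\subsection{Good formal structures}

\begin{defn} \label{D:good}
Let $(Y,D) \to (T,D_T)$ be a logarithmic model, let $y \in Y$, and put $R = \widehat{\calO}_{Y,y}$. A form is \emph{logarithmic} at $y$ if it lies in $\Omega_Y \otimes R$. It has a \emph{clean pole} at $y$ if it equals $\eta/g$, where $\eta$ is a member of a basis of $\Omega_Y \otimes R$ and $g$ is a monomial in the maximal ideal of $R$.

Let $\calE$ be a vector bundle on $Y \setminus D$ with an integrable connection relative to $T$. A \emph{good formal structure} for $\calE$ at $y$ is a decomposition
\[
\calE \otimes R(*D) \cong \bigoplus_\alpha E(\omega_\alpha) \otimes \calR_\alpha
\]
satisfying the following conditions.
\begin{enumerate}
\item[(i)] Each $\calR_\alpha$ has a basis whose connection matrix is logarithmic.
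\item[(ii)] Each $\omega_\alpha$ is a closed rational relative form on $Y$, which is either logarithmic at $y$ or has a clean pole there.
\item[(iii)] For $\alpha \neq \beta$, the form $\omega_\alpha - \omega_\beta$ has a clean pole at $y$.
\end{enumerate}
\end{defn}

\begin{remark}
In \cite{sabbah, gf3}, the forms are exact and the conditions are imposed on their primitives. In a family one must allow forms such as $\hbar^{-1} \dlog x$, which are not exact modulo logarithmic forms. When $S$ is a point, our condition is Kato's cleanness \cite{kato-clean}, which is slightly weaker than the usual one: it is satisfied by $E(d(z/x))$ at the origin. See however Remark~\ref{R:absolute}.
\end{remark}

\subsection{The main theorem}

\begin{theorem} \label{T:main}
Let $S$ be as in Hypothesis~\ref{H:base}. Let $X$ be an integral proper $S$-scheme dominating $S$, with function field $K$. Let $U$ be a dense open subscheme of $X$ which is smooth over $S$. Let $\calE$ be a vector bundle on $U$ with an integrable connection relative to $S$. Then there are a logarithmic model $(Y,D) \to (T,D_T)$ of $K/K_0$ and an alteration $Y \to X$ carrying $Y \setminus D$ into $U$, such that the following statements hold at every $y \in Y$.
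\begin{enumerate}
\item[(a)]
The pullback of $\calE$ has a basis over $\calO_{Y,y}(*D)$ whose connection matrix is $\diag(\omega_1,\dots,\omega_r)$ plus a logarithmic matrix, where the $\omega_i$ are closed rational forms.
\item[(b)]
The pullback of $\calE$ has a good formal structure at $y$. It is obtained from the basis in \emph{(a)} by a change of basis in $\GL_r(\widehat{\calO}_{Y,y})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Shrink $U$ so that $\calE$ is free, and fix a basis. Let $\overline{K}$ be an algebraic closure of $K$. For each valuation ring of $\overline{K}$ containing $\QQ$, Theorem~\ref{T:valued} gives a basis of $\calE \otimes \overline{K}$ whose connection matrix is $\diag(\omega_i)$ plus a matrix of finite sums $\sum a \dlog f$. The finitely many coefficients $a$ lie in the valuation ring. This last condition is open on the space of such valuation rings, and that space is quasicompact. So we can choose finitely many of these bases, in such a way that every valuation ring contains all of the coefficients $a$ attached to one of them.

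All of these data are defined over a finite extension of $K$. Apply Proposition~\ref{P:monomial} and Remark~\ref{R:dominate} to this extension, to the normalization of $X$ in it, and to the inverse image of $X \setminus U$. For each chosen basis, include in $\calF$ the elements $f$, the nonzero coefficients $a$, and the determinant and nonzero entries of the change of basis from the fixed basis. Include in $\calW$ the nonzero forms among the $\omega_i$ and the $\omega_i - \omega_j$.

Each chosen basis is now a basis over $\calO_Y(*D)$, and each $\dlog f$ is a section of $\Omega_Y$. Given $y$, choose a valuation ring of $\overline{K}$ dominating $\calO_{Y,y}$. It contains the coefficients $a$ of one of the bases, and these lie in $\calO_{Y,y}$ by \eqref{eq:valuation}. This proves (a).

For (b), put $R = \widehat{\calO}_{Y,y}$. We argue by induction on the rank, for any integrable connection over $R(*D)$ whose matrix is a diagonal matrix formed from some of the $\omega_i$, plus a logarithmic matrix. Call the first diagonal entry $\omega_1$. If every $\omega_i - \omega_1$ is logarithmic at $y$, then the module is $E(\omega_1) \otimes \calR$ with $\calR$ as in (i), and we stop.

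Otherwise, by Proposition~\ref{P:monomial}, the largest of the ideals $\frakc(\omega_i - \omega_1) R$ is $g^{-1}R$, for some monomial $g$ in the maximal ideal. Take a basis of commuting logarithmic derivations. Choose $\del$ in this basis so that at least one of the elements
\[
\lambda_i = g \cdot (\omega_i - \omega_1)(\del) \in R
\]
is a unit. Divide the indices into two groups, according to whether $\lambda_i$ is a unit. Both groups are nonempty, since $\lambda_1 = 0$.

Twist by $E(-\omega_1)$, so that the connection is defined over $R[1/g]$. The operator $g\nabla_\del$ is $g\del + A$, with $A \equiv \diag(\lambda_i) \pmod{g}$. The derivation $g\del$ maps $g^k R$ into $g^{k+1} R$. So on matrices over $g^k R/g^{k+1}R$, the maps $\Phi_{12}$ and $\Phi_{21}$ of Lemma~\ref{L:split} multiply each entry by a unit $\lambda_i - \lambda_j$. As $R$ is $g$-adically complete, the lemma applies with $\pi = g$ and $\delta = g\del$. By Remark~\ref{R:commute}, it gives $G \equiv 1 \pmod{g}$ which makes the whole connection block diagonal.

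Since $g(\omega_i - \omega_1)$ is logarithmic and $G \equiv 1 \pmod{g}$, the new connection matrix is still $\diag(\omega_i)$ plus a logarithmic matrix. We may thus apply the induction hypothesis to the two blocks. If $i$ and $j$ lie in different groups, then $\omega_i - \omega_j$ has content $g^{-1}R$, which gives (iii). Condition (ii) follows from Proposition~\ref{P:monomial}.
\end{proof}

\begin{remark} \label{R:absolute}
Suppose that $S$ is the spectrum of a field. We indicate how Theorem~\ref{T:main}(a) gives back the theorem of Kedlaya and Mochizuki for algebraic varieties.

The quotient of the meromorphic de Rham complex of $(Y,D)$ by the logarithmic one is exact. So locally $\omega_i$ is $d\phi_i$ plus a logarithmic form, with $\phi_i \in \calO_Y(*D)$. The irregularity of $\calE$ along a divisorial valuation $w$ centered in this neighborhood is then $\sum_i \max\{0, -w(\phi_i)\}$. Hence the irregularity b-divisor of $\calE$ is Cartier on $Y$ in the sense of \cite{gf3}, and by taking norms, on $X$. The same holds for $\End(\calE)$. The numerical criterion \cite[Proposition~3.1.2]{gf3} now yields a resolution of turning points by a modification.
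\end{remark}

\section{Irregularity sheaves} \label{sec:example}

We end by showing that irregularity need not be computed by an ideal on the original space, even in the absence of parameters.

\subsection{A counterexample}

For $w$ a divisorial valuation with value group $\ZZ$, write $\Irr_w(M)$ for the irregularity of $M$ along the corresponding divisor. Recall how it behaves under an extension $K'/K$ of function fields over $\CC$. If $w$ restricts to $e \cdot s$, with $s$ divisorial, then $\Irr_w(M \otimes K') = e \Irr_s(M)$. If $w$ is trivial on $K$, then $\Irr_w(M \otimes K') = 0$.

\begin{theorem} \label{T:example}
There is a flat meromorphic connection $\calE$ of rank $2$ on $\mathbb{A}^3_\CC$ with the following property. There do not exist an integer $m \neq 0$ and a nonzero fractional ideal $\fraka$ of the local ring at the origin such that $m \Irr_w(\calE) = w(\fraka)$ for all divisorial valuations $w$ centered at the origin.
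\end{theorem}
\begin{proof}
Let $C$ be the elliptic curve $y^2 = x^3 - 1$, with origin $o$. The form $x\,dx/y$ has a double pole at $o$, with no residue, and no other poles. Choose $h \in \CC(C)$ with a simple pole at $o$ such that $x\,dx/y + dh$ is regular at $o$. Let $G \to C$ be the $\mathbb{A}^1$-bundle with fibre coordinate $u$ over $C \setminus \{o\}$, and $u' = u - h$ near $o$. The closed form
\[
\omega = du + x\,dx/y
\]
is regular on $G$. So $E(\omega)$ and $E(-\omega)$ have irregularity $0$ along each prime divisor of $G$. They have irregularity $1$ along the divisor $u = \infty$.

Every regular function on $G$ is constant. Indeed, write it as $\sum_{j \leq d} f_j u^j$, with $f_j$ regular on $C \setminus \{o\}$ and $f_d \neq 0$. Rewriting it in terms of $u'$ shows that $f_d$ is regular at $o$, hence constant. If $d > 0$, it also shows that $f_{d-1} + d \cdot f_d h$ is regular at $o$. Then $f_{d-1}$ has exactly one pole on $C$, and this pole is simple, which is impossible.

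The involution $(x,y,u) \mapsto (x,-y,-u)$ negates $\omega$. Its fixed field in $\CC(G)$ is the rational function field $K_1 = \CC(x,u/y)$. Let $M$ be $E(\omega)$ viewed as a $\nabla$-module of rank $2$ over $K_1$. Then $M \otimes_{K_1} \CC(G) \cong E(\omega) \oplus E(-\omega)$. Let $t_0,t_1,t_2$ be the coordinates on $\mathbb{A}^3$. Identify its function field with $K_1(t_0)$ by setting $x = t_1/t_0$ and $u/y = t_2/t_0$. Let $\calE$ be the pullback of $M$.

Suppose that $m$ and $\fraka$ exist, and let $f_1,\dots,f_l$ be nonzero generators of $\fraka$. Let $\overline{f}_i t_0^{n_i}$, with $\overline{f}_i \in K_1^\times$, be the lowest term of $f_i$ as a Laurent series in $t_0$. The $t_0$-adic valuation of $K_1(t_0)$ is the order of vanishing at the origin, and it is trivial on $K_1$. Hence $\min_i n_i = 0$.

Let $s$ be a divisorial valuation of $K_1$. Let $w$ be its Gauss extension with $w(t_0) = N$. For $N$ a large integer, $w$ is divisorial and centered at the origin, and $w(f_i) = s(\overline{f}_i) + N n_i$. Therefore
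\[
m \Irr_s(M) = \min_{i : n_i = 0} s(\overline{f}_i).
\]
This identity then holds also for the divisorial valuations of $\CC(G)$. Applied to the prime divisors of $G$, it shows that the $\overline{f}_i$ with $n_i = 0$ are regular on $G$, hence constant. Applied to the divisor $u = \infty$, it now gives $2m = 0$, a contradiction.
\end{proof}

\begin{remark}
We refer to the version of \cite{gf3} dated February 16, 2019. The irregularity b-divisor is shown there to be nef (Theorem~3.2.1). The irregularity sheaf (Definition~3.2.4) is then obtained from Lemma~1.4.7, which asserts that a nef Cartier b-divisor on a regular scheme is basepoint-free. Theorem~\ref{T:example} shows that this lemma and its conclusion about irregularity fail in dimension three, even after passing to a multiple. The example does not bear on the purity theorem of \cite{gf3}, on nefness, or on the resolution procedure of Corollary~2.3.2 there.
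\end{remark}

\begin{thebibliography}{99}

\bibitem{bv}
D.G. Babbitt and V.S. Varadarajan, Deformations of nilpotent matrices over rings and reduction of analytic families of meromorphic differential equations, \textit{Mem. Amer. Math. Soc.} \textbf{55} (1985), no.~325.

\bibitem{dejong}
A.J. de Jong, Smoothness, semi-stability and alterations, \textit{Publ. Math. IH\'ES} \textbf{83} (1996), 51--93.

\bibitem{dwork-robba}
B. Dwork and P. Robba, On ordinary linear $p$-adic differential equations, \textit{Trans. Amer. Math. Soc.} \textbf{231} (1977), 1--46.

\bibitem{hartshorne}
R. Hartshorne, \textit{Ample Subvarieties of Algebraic Varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem{iwano-sibuya}
M. Iwano and Y. Sibuya, Reduction of the order of a linear ordinary differential equation containing a small parameter, \textit{K\=odai Math. Sem. Rep.} \textbf{15} (1963), 1--28.

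\bibitem{kato-clean}
K. Kato, Class field theory, $\mathcal{D}$-modules, and ramification on higher dimensional schemes, I, \textit{Amer. J. Math.} \textbf{116} (1994), 757--784.

\bibitem{kato-toric}
K. Kato, Toric singularities, \textit{Amer. J. Math.} \textbf{116} (1994), 1073--1099.

\bibitem{book}
K.S. Kedlaya, \textit{$p$-adic Differential Equations}, Cambridge Univ. Press, 2010.

\bibitem{gf1}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, I: Surfaces, \textit{Duke Math. J.} \textbf{154} (2010), 343--418.

\bibitem{gf2}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, II: Excellent schemes, \textit{J. Amer. Math. Soc.} \textbf{24} (2011), 183--229.

\bibitem{gf3}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, III: Irregularity and turning loci, arXiv:1308.5259.

\bibitem{curves}
K.S. Kedlaya, Local and global structure of connections on nonarchimedean curves, \textit{Compos. Math.} \textbf{151} (2015), 1096--1156.

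\bibitem{kedlaya-xiao}
K.S. Kedlaya and L. Xiao, Differential modules on $p$-adic polyannuli, \textit{J. Inst. Math. Jussieu} \textbf{9} (2010), 155--201.

\bibitem{mochizuki}
T. Mochizuki, Wild harmonic bundles and wild pure twistor $D$-modules, \textit{Ast\'erisque} \textbf{340} (2011).

\bibitem{mochizuki-bounded}
T. Mochizuki, Algebraic integrable connections with bounded irregularity, arXiv:2603.02750.

\bibitem{niziol}
W. Nizio\l, Toric singularities: log-blow-ups and global resolutions, \textit{J. Algebraic Geom.} \textbf{15} (2006), 1--29.

\bibitem{ohkubo}
S. Ohkubo, Duality for differential modules over complete non-archimedean valuation field of characteristic zero, arXiv:2404.16291.

\bibitem{pp}
J. Poineau and A. Pulita, The convergence Newton polygon of a $p$-adic differential equation II: Continuity and finiteness on Berkovich curves, \textit{Acta Math.} \textbf{214} (2015), 357--393.

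\bibitem{sabbah}
C. Sabbah, \'Equations diff\'erentielles \`a points singuliers irr\'eguliers et ph\'enom\`ene de Stokes en dimension 2, \textit{Ast\'erisque} \textbf{263} (2000).

\bibitem{schafke}
R. Sch\"afke, Formal fundamental solutions of irregular singular differential equations depending upon parameters, \textit{J. Dynam. Control Systems} \textbf{7} (2001), 501--533.

\bibitem{temkin1}
M. Temkin, Desingularization of quasi-excellent schemes in characteristic zero, \textit{Adv. Math.} \textbf{219} (2008), 488--522.

\bibitem{temkin2}
M. Temkin, Functorial desingularization over $\QQ$: boundaries and the embedded case, \textit{Israel J. Math.} \textbf{224} (2018), 455--504.

\bibitem{temkin-metric}
M. Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in \textit{Nonarchimedean and Tropical Geometry}, Springer, 2016, 195--285.

\bibitem{wasow}
W. Wasow, \textit{Linear Turning Point Theory}, Appl. Math. Sci. 54, Springer, 1985.

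\end{thebibliography}

\end{document}
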